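\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsfonts,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\B{\mathbb B}
\def\Qb{\overline{\mathbb Q}}
\def\Im{\operatorname{Im}}\def\im{\operatorname{im}}
\def\tr{\operatorname{tr}}\def\Tr{\operatorname{Tr}}
\def\Ad{\operatorname{Ad}}\def\ad{\operatorname{ad}}
\def\Aut{\operatorname{Aut}}\def\Frac{\operatorname{Frac}}
\def\SU{\mathrm{SU}}\def\PU{\mathrm{PU}}
\begin{document}

\begin{center}
{\LARGE\bf Cusps and arithmeticity of\\[1mm] complex hyperbolic lattices}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A lattice in $\PU(n,1)$, $n\ge2$, is arithmetic as soon as its quotient contains one non-compact arithmetic totally geodesic submanifold, for instance one modular curve. More precisely, any two unipotent elements with different fixed points determine the trace field of the lattice. The proof attaches a constant to each cusp and each Galois conjugate. Its positivity also extends Wolfart's theorem on transcendental Fourier coefficients from the triangle groups to all non-arithmetic lattices with cusps in $\PU(n,1)$, $n\ge2$, and to all non-arithmetic lattice Veech groups.
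\end{abstract}

{\tiny\tableofcontents}

\section{Introduction}

Discrete groups acting on the complex ball go back to Schwarz in one variable and to Picard in two. Both found them as monodromy groups of hypergeometric functions. Most of Schwarz's triangle groups are non-arithmetic. In higher dimension non-arithmetic lattices seem to be rare: the published examples, due to Mostow, Deligne--Mostow \cite{DM}, Deraux--Parker--Paupert \cite{DPP} and Deraux \cite{Der}, lie in $\PU(2,1)$ and $\PU(3,1)$. The groups $\PU(n,1)$ are the only simple Lie groups for which we do not know in general whether such lattices exist.

Doran, Gannon, Movasati and Shokri \cite{DGMS} wrote down the automorphic forms of the triangle groups with a cusp, and asked how the expansion coefficients reflect arithmeticity. In their formulas the coefficients become rational once $q$ is multiplied by an explicit constant $\alpha_3$. Wolfart \cite{Wo} had shown that $\alpha_3$ is transcendental for every non-arithmetic type. The conjecture of \cite{DGMS} on denominators was then studied in \cite{MS}, and M\"oller and Zagier \cite{MZ} found scaling constants of the same kind for Teichm\"uller curves of genus two. These results rest on explicit equations for the curves.

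The purpose of this paper is to show that an invariant of this kind exists at every cusp of every ball quotient, and that it vanishes only for arithmetic lattices. Let $\Gamma$ be any non-uniform lattice in $\PU(n,1)$, $n\ge2$. We obtain the following.
\begin{itemize}
\item[(i)] Every non-elementary subgroup containing a parabolic element has the same adjoint trace field as $\Gamma$ (Theorem \ref{trace} and Corollary \ref{sub}).
\item[(ii)] If $\Gamma\backslash\B$ contains a single non-compact arithmetic totally geodesic submanifold of real dimension at least two, then $\Gamma$ is arithmetic (Corollary \ref{geod}).
\item[(iii)] If the automorphic functions with algebraic Fourier--Jacobi coefficients have transcendence degree $n$, then $\Gamma$ is arithmetic (Theorem \ref{fourier}). This holds also for Fuchsian groups with a modular embedding.
\end{itemize}

The closest earlier criterion to (ii) is that of Bader--Fisher--Miller--Stover \cite{BFMS} and Baldi--Ullmo \cite{BU}. It requires \emph{infinitely many} maximal totally geodesic submanifolds, which need be neither arithmetic nor non-compact. Statement (ii) is false in real hyperbolic space, where Gromov and Piatetski-Shapiro \cite{GPS} glue non-arithmetic manifolds from arithmetic pieces. Hunt proposed a complex version of their construction, studied in \cite{Pa,We}. By (ii), it can never produce a non-arithmetic lattice if one of the pieces has a cusp.

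For Veech groups, Kenyon and Smillie \cite{KS} proved that the trace of one hyperbolic element generates the trace field. The use of the Schwarz lemma to compare Galois conjugates of traces is taken from \cite{SW,Mc}. In higher dimension that argument does not suffice, because a holomorphic map can be isometric on one disc and contract elsewhere. We use Julia's boundary form of the lemma instead, and show that its error term is the same on all discs entering a given cusp.

The only transcendence result we need is Baker's theorem. The general theorems on periods announced by OpenAI in December 2026 (see the account in \cite{Xi}) are not used.

The paper is organized as follows. Section 2 introduces the constant attached to a cusp. Section 3 applies it to trace fields and Section 4 to Fourier coefficients. Section 5 works through some triangle groups and says what remains open. All proofs are in Section 6, and the linear algebra they use is in Appendix A.

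We use the following notation.
\begin{itemize}
\item $\B$: the complex $n$-ball; $X=\Gamma\backslash\B$;
\item $K=K(\Gamma)$: the field generated by the numbers $\tr\Ad\gamma$, $\gamma\in\Gamma$;
\item $\gamma_\sigma$, $V_\sigma$: the conjugates, under $\sigma\in\Aut(\C)$, of a matrix $\gamma$ and of the standard representation $V$;
\item $(\tau,z)$: Siegel coordinates at a cusp; $q=e^{2\pi i\tau}$ and $y=\Im\tau-|z|^2$;
\item $N$: the logarithm of the generating vertical translation;
\item $y_\sigma$, $d_\sigma$: the conjugate height and the defect of the cusp (see \S2.3).
\end{itemize}

\section{Galois conjugates of a lattice}

\subsection{Background}

Let $V=\C^{n+1}$ carry a Hermitian form $Q$ of signature $(1,n)$, so that $\B$ is the set of positive lines. We replace lattices in $\PU(n,1)$ by their preimages in $\SU(n,1)$. The field $K$ is a commensurability invariant \cite{Vi}, and $X$ is quasi-projective \cite{Mok}.

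Call a non-uniform lattice \emph{admissible} if some torsion-free subgroup of finite index satisfies two conditions:
\begin{itemize}
\item[(H1)] the traces of its elements are algebraic integers;
\item[(H2)] for every $\sigma\in\Aut(\C)$, the local system $V_\sigma$ underlies a polarized complex variation of Hodge structure.
\end{itemize}

\emph{For $n\ge2$ every non-uniform lattice is admissible.} See \cite[Theorem 1.3.1]{BU}, and also \cite[Theorem 1.3]{BFMS}. Indeed $H^1(\Gamma,\Ad)=0$ by \cite{GR}, so every $V_\sigma$ is rigid. Then (H1) comes from \cite{EG}, and (H2) from the theorem of Simpson and Mochizuki that rigid local systems underlie variations \cite[Chapter 10]{Mo}.

For $n=1$, admissibility means having a modular embedding. This holds for the triangle groups with a cusp \cite{CW} and for all lattice Veech groups \cite{Mc,Moe}.

An admissible lattice is arithmetic if and only if $K=\Q$. One direction follows from (H1) and \cite{Vi}. The other holds because a compact Galois conjugate cannot contain unipotent elements. We shall also use Deligne's theorem \cite[Proposition 1.13]{De}. On a smooth quasi-projective variety, a polarizable variation on an irreducible local system is unique up to renumbering. If the local system is a sum of pairwise non-isomorphic irreducible ones, then each summand is a subvariation.

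\subsection{Coordinates at a cusp}

Write vectors as $(\tau,z,u)\in\C\oplus\C^{n-1}\oplus\C$, with $Q=\Im(\tau\bar u)-|z|^2$. Setting $u=1$ identifies $\B$ with the domain $y=\Im\tau-|z|^2>0$. Place a cusp at $\xi=(1,0,0)$.

After passing to a subgroup of finite index, $\Gamma$ satisfies (H1) and (H2) and all its cusp stabilizers are unipotent. We assume this from now on, except in the statements of Sections 3 and 4. The stabilizer $\Gamma_\infty$ of $\xi$ consists of Heisenberg translations
$$h(\lambda,t):(\tau,z)\mapsto(\tau+2i\langle z,\lambda\rangle+t+i|\lambda|^2,\ z+\lambda),\qquad t\in\R,$$
where $\lambda$ runs through a lattice $\Lambda\subset\C^{n-1}$. Scale the coordinates so that $h(0,1)=1+N$ generates the \emph{vertical translations}, those with $\lambda=0$. The operator $N$ has rank one and square zero.

\subsection{The defect of a cusp}

We first need to know that the conjugate variations have only two Hodge pieces.

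\begin{prop}\label{weight}
Let $\Gamma$ be admissible and $\sigma\in\Aut(\C)$. There are an invariant non-degenerate Hermitian form $Q_\sigma$ on $V_\sigma$ and an equivariant holomorphic family $F_\sigma(x)$, $x\in\B$, of maximal positive subspaces of $V_\sigma$.
\end{prop}

Changing the sign of $Q_\sigma$ on $F_\sigma(x)^\perp$ gives the Hodge norm at $x$. Using the corresponding operator norm, put
$$y_\sigma(x)=1/\|N_\sigma\|_x.$$
When $\sigma$ is the identity, $y_\sigma=y$.

\begin{theo}\label{defect}
Let $\Gamma$ be admissible, fix a cusp, and let $\sigma\in\Aut(\C)$.
\begin{enumerate}
\item[(i)] As $\Im\tau\to\infty$ with $z$ fixed, $y_\sigma-y$ tends to a number $d_\sigma\ge0$ which does not depend on $z$.
\item[(ii)] If $\sigma$ is not the identity on $K$, then $d_\sigma>0$, and $y_\sigma>y$ everywhere on $\B$.
\item[(iii)] If $\gamma\in\Gamma_\infty$ and $(\gamma-1)^2=\kappa N$, then $|\sigma(\kappa)|\le|\kappa|$.
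\end{enumerate}
\end{theo}

We call $d_\sigma$ the \emph{defect}. For $n=1$ it is $\lim\Im(\varphi_\sigma(\tau)-\tau)$, where $\varphi_\sigma$ is a component of the modular embedding. For $n\ge2$ the essential point is the independence of $z$.

\section{Trace fields via parabolic elements}

For a unipotent element $\gamma\ne1$, let $R(\gamma)$ be the last non-zero power of $\gamma-1$. It is $\gamma-1$ for a vertical translation and $(\gamma-1)^2$ otherwise.

\begin{theo}\label{trace}
Let $\Gamma$ be a non-uniform lattice in $\SU(n,1)$, where either $n\ge2$, or $n=1$ and $\Gamma$ has a modular embedding. Let $\gamma,\gamma'\in\Gamma$ be non-trivial unipotent elements fixing different points of $\partial\B$, and put
$$\mu=\tr\big(R(\gamma)R(\gamma')\big).$$
Then $\mu^2\in K$, and $|\sigma(\mu)|<|\mu|$ for every $\sigma\in\Aut(\C)$ which is not the identity on $K$. Consequently $K=\Q(\mu^2)$, and $\Gamma$ is arithmetic if and only if $\mu^2\in\Q$.
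\end{theo}

For two vertical translations, $\mu=\tr(\gamma\gamma')-(n+1)$. So the trace of one matrix decides arithmeticity.

\begin{coro}\label{sub}
Let $\Gamma$ be as in Theorem \ref{trace}, and let $\Delta\subset\Gamma$ be a non-elementary subgroup containing a parabolic element. Then $K(\Delta)=K(\Gamma)$. If $\Delta$ is also contained in some arithmetic lattice of $\SU(n,1)$, then $\Gamma$ is arithmetic.
\end{coro}

Here $\Delta$ may be free of rank two and of infinite index.

\begin{coro}\label{geod}
Let $\Gamma$ be a lattice in $\PU(n,1)$, $n\ge2$. Let $Y$ be an immersed totally geodesic suborbifold of $X$ which is non-compact, of finite volume, and of real dimension at least two.
\begin{enumerate}
\item[(i)] If $Y$ is arithmetic, then $\Gamma$ is arithmetic.
\item[(ii)] If $Y$ is complex, then $Y$ and $X$ have the same adjoint trace field.
\end{enumerate}
\end{coro}

In (i), $Y$ may be real or complex hyperbolic. Section 5 shows that the word ``non-compact'' cannot be omitted.

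\section{Fourier coefficients}

By an \emph{automorphic function} we mean a rational function on $X$. Its Fourier--Jacobi expansion at the cusp, developed around $z=0$, lies in the fraction field of $\C[[q,z]]$.

Call the Siegel coordinates \emph{rational} if $t\in\Q$ for every $h(\lambda,t)\in\Gamma$. For $n=1$ this is no condition. For $n\ge2$ it can always be arranged by moving the origin of $z$. Indeed, the commutators in $\Gamma_\infty$ show that $4\Im\langle\lambda,\lambda'\rangle\in\Z$ on $\Lambda$, and a change of origin alters $t$ by an arbitrary real linear function of $\lambda$.

Fix rational coordinates and any basis $z'$ of the linear functions of $z$. We say that an automorphic function has \emph{algebraic coefficients} if its expansion lies in $\Frac\Qb[[q,z']]$. The freedom in $z'$ is there to absorb periods, as in the arithmetic case \cite{Sh}. The variable $q$ is not rescaled.

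\begin{theo}\label{fourier}
Let $\Gamma$ be as in Theorem \ref{trace}. If $n$ algebraically independent automorphic functions have algebraic coefficients at some cusp, then $\Gamma$ is arithmetic.
\end{theo}

\begin{coro}\label{veech}
Let $\Gamma$ be a non-arithmetic Fuchsian lattice with a cusp and a modular embedding, for example the Veech group of a non-arithmetic Teichm\"uller curve of any genus. Then every non-constant meromorphic automorphic form of integral weight has a transcendental Fourier coefficient at every cusp.
\end{coro}

\section{Observations and open questions}

The lattices of \cite{DM} with weights $\frac1{12}(4,4,4,5,7)$ and $\frac1{12}(3,3,3,3,5,7)$ are non-uniform and non-arithmetic, with $K=\Q(\sqrt3)$. Merging weights gives totally geodesic curves uniformized by triangle groups. Table 1 lists four of them. Arithmeticity is read from \cite{Ta}, and $\mu$ is computed from the generator $\gamma_3$ of \cite{DGMS} and its conjugate by $\gamma_1$.

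\begin{center}
\emph{Table 1.} Triangle groups in non-arithmetic ball quotients\\[2mm]
\begin{tabular}{c|c|c|c|c}
lattice & curve & type & arithmetic & $|\mu|$\\ \hline
$(4,4,4,5,7)$ & $(8,4,5,7)$ & $(4,12,\infty)$ & no & $6+3\sqrt3$\\
$(4,4,4,5,7)$ & $(4,4,9,7)$ & $(3,12,12)$ & yes & no cusp\\
$(3,3,3,3,5,7)$ & $(6,6,5,7)$ & $(12,12,\infty)$ & no & $8+4\sqrt3$\\
$(3,3,3,3,5,7)$ & $(9,3,5,7)$ & $(3,6,\infty)$ & no & $4+2\sqrt3$
\end{tabular}
\end{center}

The second row is a compact arithmetic curve in a non-arithmetic quotient. The other rows agree with Theorem \ref{trace}.

The last two curves enter the same cusp. For both, the product formula in Theorem 1 of \cite{DGMS} gives $\alpha_3\in\Qb\cdot(2+\sqrt3)^{-\sqrt3}$. Theorem \ref{defect}(i) explains why two different triangle groups share this transcendental factor. These examples are not used in the proofs.

Three problems are left open. We do not decide whether non-arithmetic lattices exist for $n\ge4$. We say nothing about Fuchsian groups without a modular embedding. In particular, we do not prove the expectation of \cite{DGMS} that every non-arithmetic Fuchsian group has infinitely many primes in its denominators.

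\section{Proofs}

\subsection{Proof of Proposition \ref{weight}}

Let $F^\bullet(\tau,z)$ be the Hodge filtration given by (H2), and $Q_\sigma$ its polarization. There are at least two Hodge pieces, since $V_\sigma$ is not unitary. We show that there are exactly two, and that they are adjacent. The proposition then follows, after changing the sign of $Q_\sigma$ if necessary. The case $n=1$ is clear from irreducibility, so let $n\ge2$.

Put $I=\im N_\sigma$ and $P=\ker N_\sigma$. The following three facts are evident for $V$, and are preserved by $\sigma$:
\begin{itemize}
\item $\Gamma_\infty$ acts trivially on $I$, $P/I$ and $V_\sigma/P$;
\item its fixed space is $I$;
\item an invariant subspace not contained in $P$ is all of $V_\sigma$.
\end{itemize}

We apply Schmid's theorems \cite[4.12 and 6.16]{Sch} to $V_\sigma\oplus\overline{V_\sigma}$. The filtration $e^{-\tau N_\sigma}F^\bullet(\tau,z)$ extends holomorphically across $q=0$. Its value $F^\bullet_\infty(z)$ there defines a limit mixed Hodge structure with weight filtration $I\subset P\subset V_\sigma$. Griffiths transversality in $z$ passes to the limit. Equivariance gives
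\begin{equation}\label{equiv}
F^\bullet_\infty(z+\lambda)=e^{sN_\sigma}\gamma_\sigma F^\bullet_\infty(z),\qquad\gamma=h(\lambda,t)\in\Gamma_\infty,
\end{equation}
for some $s\in\C$ depending on $\gamma$ and $z$.

The filtration induced on $P/I$ is a polarized variation on the compact torus $\C^{n-1}/\Lambda$ with trivial monodromy. It is therefore constant. Number the filtration so that $F^1_\infty\not\subset P$ and $F^2_\infty\subset P$. Since $N_\sigma$ induces an isomorphism $V_\sigma/P\to I$ lowering the Hodge level by one, we have $I\subset F^0_\infty$ and $I\cap F^1_\infty=0$.

The space $F^2_\infty+I$ is constant. So the derivative of a section of $F^2_\infty$ lies in $(F^2_\infty+I)\cap F^1_\infty=F^2_\infty$, and $F^2_\infty$ is constant. By \eqref{equiv} it is invariant under $\Gamma_\infty$. Hence $(\gamma_\sigma-1)F^2_\infty\subset F^2_\infty\cap I=0$. Thus $F^2_\infty$ lies in the fixed space $I$, and so it is zero.

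Likewise $F^0_\infty=F^1_\infty+(F^0_\infty\cap P)$. The second summand is constant, and derivatives of sections of the first lie in $F^0_\infty$. So $F^0_\infty$ is constant. It contains $I$, so \eqref{equiv} shows that it is invariant. As it is not contained in $P$, it equals $V_\sigma$. Therefore $F^2=0$ and $F^0=V_\sigma$. \qed

\subsection{Proof of Theorem \ref{defect}}

\emph{Step 1: extension to the cusp.} The operator $N_\sigma$ is nilpotent of rank one and skew for $Q_\sigma$. So we can write $V_\sigma=\C\oplus V_0\oplus\C$ as in Appendix A, with $N_\sigma(\tau,v,u)=(\epsilon u,0,0)$ and $\epsilon=\pm1$. Describe $F_\sigma(\tau,z)$ by the holomorphic functions $w,a,b,c$ of \eqref{graph}. Under $\tau\mapsto\tau+1$, the functions $a,b,c$ are invariant and $w$ increases by $\epsilon$.

By \eqref{bounds}, $e^{2\pi iw}$ is bounded and has no zeros on each punctured disc $0<|q|<e^{-2\pi|z|^2}$. Its winding number is $\epsilon$. Hence $\epsilon=1$, it has a simple zero at $q=0$, and $w-\tau$ extends holomorphically across $q=0$. The bounds \eqref{bounds} now show that $a,b,c$ grow at most logarithmically, so they extend as well. Denote the values of $w-\tau,a,b,c$ at $q=0$ by $w_0(z),a_0(z),b_0(z),c_0(z)$.

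The function $c_0$ is entire and bounded, hence constant. Also $\|c_0\|<1$, by the maximum principle in $q$. Replacing $V_+$ by the graph of $c_0$, we may assume $c_0=0$.

\medskip
\emph{Step 2: the limit is constant.} By \eqref{min}, the function $y_\sigma-y$ extends continuously to $q=0$, with value
\begin{equation}\label{dz}
d(z)=\Im w_0(z)-|a_0(z)|^2-\tfrac14|b_0(z)|^2+|z|^2.
\end{equation}
Both $y_\sigma$ and $y$ are invariant under $\Gamma_\infty$, so $d$ is $\Lambda$-periodic.

For $\gamma=h(\lambda,t)\in\Gamma_\infty$, the conjugate $\gamma_\sigma$ has the form $h(\lambda',t')$ of \eqref{heis}. By \eqref{law},
\begin{equation}\label{affine}
a_0(z+\lambda)=a_0(z)+\lambda'_-,\qquad b_0(z+\lambda)=b_0(z)-2i\langle\,\cdot\,,\lambda'_+\rangle.
\end{equation}
The derivatives of $a_0$ and $b_0$ are thus entire and periodic, so $a_0$ and $b_0$ are affine. By \eqref{dz}, the complex Hessian of $d$ is constant. Its integral over the torus $\C^{n-1}/\Lambda$ vanishes, so the Hessian is zero. Thus $d$ is pluriharmonic and periodic, and equals a constant $d_\sigma$.

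The vanishing of the Hessian, evaluated on $\lambda\in\Lambda$, says that
\begin{equation}\label{iso}
|\lambda|^2=|\lambda'_+|^2+|\lambda'_-|^2.
\end{equation}
By \eqref{square}, $\kappa=2i|\lambda|^2$ and $\sigma(\kappa)=2i(|\lambda'_-|^2-|\lambda'_+|^2)$. So \eqref{iso} proves (iii).

\medskip
\emph{Step 3: the minimum principle.} Fix $z$. By \eqref{min}, $y_\sigma-y$ is a continuous minimum of superharmonic functions on the full disc $|q|<e^{-2\pi|z|^2}$. It is therefore superharmonic. At the boundary of the disc $y$ tends to zero, while $y_\sigma>0$. So $y_\sigma-y$ is either positive on the whole disc or identically zero. Its value at the centre is $d_\sigma$, whatever $z$ is. This completes (i), and leaves two possibilities:
$$d_\sigma>0\ \text{ and }\ y_\sigma>y\ \text{ on }\B,\qquad\text{or}\qquad d_\sigma=0\ \text{ and }\ y_\sigma=y\ \text{ on }\B.$$

\emph{Step 4: the case of equality.} Suppose $y_\sigma=y$. Let $C_\sigma(x)$ be the involution equal to $1$ on $F_\sigma(x)$ and to $-1$ on its orthogonal complement. Let $C(x)$ be the same involution for $V$. Put $N^\gamma=\gamma N\gamma^{-1}$. By \eqref{norm} and equivariance,
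\begin{equation}\label{pair}
\tr\big(N^\gamma_\sigma C_\sigma(x)\big)=\frac{-i}{y(\gamma^{-1}x)}=\tr\big(N^\gamma C(x)\big)\qquad(\gamma\in\Gamma,\ x\in\B).
\end{equation}

By Borel density, the adjoint representation of $\Gamma$ on $\mathfrak{sl}_{n+1}(\C)$ is irreducible, and so is its conjugate by $\sigma$. The elements of $\mathfrak{sl}_{n+1}(\C)$ trace-orthogonal to every $C_\sigma(x)$ form an invariant subspace for the conjugate action. It does not contain $N_\sigma$, so it is zero.

By \eqref{pair}, every complex linear relation among the $N^\gamma$ therefore holds also among the $N^\gamma_\sigma$. The $N^\gamma$ span $\mathfrak{sl}_{n+1}(\C)$. Hence $N^\gamma\mapsto N^\gamma_\sigma$ extends to a non-zero linear map intertwining the two adjoint representations. This map is an isomorphism, so $\sigma(\tr\Ad\gamma)=\tr\Ad\gamma$ for all $\gamma$. Thus $\sigma$ is the identity on $K$, which proves (ii). \qed

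\subsection{Proof of Theorem \ref{trace} and its corollaries}

Replacing $\gamma$ and $\gamma'$ by positive powers multiplies $\mu$ by a positive integer. So we may pass to a subgroup of finite index as in \S2.2.

Let $A=\log\gamma$ and $A'=\log\gamma'$. Then $R(\gamma)=A^k$ and $R(\gamma')=A'^{\,l}$ with $k,l\in\{1,2\}$. We have $(\ad A)^{2k}Z=(-1)^k\binom{2k}{k}A^kZA^k$, and similarly for $A'$. Hence
\begin{equation}\label{adtrace}
\tr\big((\ad A)^{2k}(\ad A')^{2l}\big)=(-1)^{k+l}\binom{2k}{k}\binom{2l}{l}\mu^2.
\end{equation}
Since $\ad A$ is a rational polynomial in $\Ad\gamma$, this gives $\mu^2\in K(\langle\gamma,\gamma'\rangle)\subset K$.

Let $N,N'$ and $y,y'$ be the data of \S2.2 at the two cusps. Write $R(\gamma)=\kappa N$ and $R(\gamma')=\kappa'N'$. Then $|\sigma(\kappa)|\le|\kappa|$: for a vertical translation $\kappa$ is an integer, and otherwise this is Theorem \ref{defect}(iii). The same holds for $\kappa'$.

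Take $x$ on the real geodesic joining the two cusps, and suppose $\sigma$ is not the identity on $K$. By \eqref{cs} and Theorem \ref{defect}(ii),
$$|\tr(N_\sigma N'_\sigma)|\le\frac1{y_\sigma(x)\,y'_\sigma(x)}<\frac1{y(x)\,y'(x)}=|\tr(NN')|.$$
Thus $|\sigma(\mu)|<|\mu|$. No embedding of $K$ other than the identity fixes $\mu^2$, so $K=\Q(\mu^2)$. \qed

\medskip
\emph{Proof of Corollary \ref{sub}.} Some power $\gamma$ of the parabolic element is unipotent. Let $\gamma'$ be its conjugate by an element of $\Delta$ which moves its fixed point. By \eqref{adtrace}, $K(\Gamma)=\Q(\mu^2)\subset K(\Delta)$. An arithmetic lattice containing $\Delta$ is non-uniform, so its trace field is $\Q$. \qed

\medskip
\emph{Proof of Corollary \ref{geod}.} Up to finite index, the stabilizer of a lift of $Y$ is the product of a compact group and a group $H$ commuting with it. Here $H$ is $\SU(m,1)$ or $\mathrm{SO}(m,1)^\circ$. Let $\Gamma_Y\subset H$ be a lattice uniformizing a finite cover of $Y$. A non-trivial unipotent element of $\Gamma_Y$ lifts to a parabolic element of $\Gamma$. A power of the lift is unipotent, and so has trivial compact component. Thus every unipotent element of $\Gamma_Y$ has a power in $\Gamma$.

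(i) Being arithmetic and non-uniform, $\Gamma_Y$ is commensurable with the integer points of a $\Q$-form of $H$. That form has a non-zero rational nilpotent element $e$, which lies in a rational $\mathfrak{sl}_2$-triple $(e,h,f)$ by the Jacobson--Morozov theorem. For a suitable integer $r>0$, both $\exp(re)$ and $\exp(rf)$ belong to $\Gamma$. Their fixed points are different. Representations of $\mathfrak{sl}_2$ are defined over $\Q$, so the corresponding number $\mu$ is rational. Now apply Theorem \ref{trace}.

(ii) Choose a vertical translation $1+N$ in $\Gamma\cap\Gamma_Y$. Its $\Gamma_Y$-conjugates also lie in $\Gamma$. Formula \eqref{adtrace} in $\mathfrak{sl}_{m+1}$, together with Theorem \ref{trace}, gives $K(\Gamma)\subset K(\Gamma_Y)$.

Conversely, the $\Gamma_Y$-conjugates of $N$ span $\mathfrak{sl}_{m+1}(\C)$. The traces of their pairwise products lie in $K(\Gamma)$, being rational multiples of values of the Killing form of $\mathfrak{sl}_{n+1}$. In a basis consisting of such conjugates, $\Ad\Gamma_Y$ therefore has entries in $K(\Gamma)$. \qed

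\subsection{Proof of Theorem \ref{fourier} and Corollary \ref{veech}}

Passing to a subgroup of finite index replaces $q$ by a root of $q$, and preserves the hypothesis. So we may assume that $\Gamma$ is as in \S2.2, and that the number field $L=\Q(\tr\gamma:\gamma\in\Gamma)$ does not shrink on further subgroups of finite index.

\medskip
\emph{Step 1: a family of abelian varieties.} Every $V_\sigma$ has an invariant Hermitian form, so $\sigma(\tr\gamma^{-1})=\overline{\sigma(\tr\gamma)}$. Hence $L$ is totally real or CM. Let $L^+$ be its maximal real subfield.

The algebra $L[\Gamma]$ is an $L$-form of $\operatorname{End}V$, and it contains the rank one operator $N$. So $V_L=L[\Gamma]\xi$ is an $L$-form of $V$. The skew-Hermitian form $\psi=-2iQ$ satisfies $Nv=\psi(v,\xi)\xi$. By invariance it takes values in $L$ on $V_L$.

Regard $V_L$ as a $\Q$-vector space of dimension $2g$, with symplectic form $E=\Tr_{L/\Q}\psi$. Its complexification is the sum of the $V_\sigma$, where $\sigma$ now runs over the embeddings of $L$. These summands are pairwise non-isomorphic. Since $\epsilon=1$ in Step 1 of \S6.2, we may take $Q_\sigma=\frac i2\psi_\sigma$.

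By Deligne's uniqueness theorem, $F_{\bar\sigma}=\overline{F_\sigma^\perp}$. In particular $d_{\bar\sigma}=d_\sigma$, and $F=\bigoplus F_\sigma$ is a positive Lagrangian for $E$. Any rational symplectic basis then gives a holomorphic map $\Omega$ from $\B$ to the Siegel upper half-space. By (H1), $\Gamma$ preserves a lattice in $V_L$. So for each level $M$, a subgroup of finite index acts through the principal congruence subgroup of level $M$ in $\mathrm{Sp}_{2g}(\Z)$.

\medskip
\emph{Step 2: the limit at $z=0$.} As the coordinates are rational, the operators $X_\lambda=\log h(\lambda,t)-tN$, for $h(\lambda,t)\in\Gamma_\infty$, lie in $L[\Gamma]$. The plane $\{z=0\}\subset V$ is the common kernel of those complex linear combinations of the $X_\lambda$ which map $V$ into $\C\xi$. It is therefore defined over $L$.

Choose an isotropic $\eta\in V_L$ in this plane with $\psi(\eta,\xi)=1$. We get an $L$-rational decomposition $L\xi\oplus V_0\oplus L\eta$, with $V_0$ the orthogonal complement of the plane. Use its conjugates in \S6.2. With this choice $h(\lambda,t)_\sigma=h(\lambda',t)$, with the same rational number $t$.

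We claim that $a_0(0)=0$ and $b_0(0)=0$ for every $\sigma$. By \eqref{law} and \eqref{iso},
\begin{equation}\label{w0}
w_0(\lambda)-w_0(0)=2i\langle a_0(0),\lambda'_-\rangle-b_0(0)(\lambda'_+)\qquad(\lambda\in\Lambda).
\end{equation}
By \eqref{affine}, $\lambda'_-$ is complex linear in $\lambda$ and $\lambda'_+$ is antilinear. So the right side of \eqref{w0} is antilinear. Since \eqref{dz} is constant and the quadratic terms in it cancel, $w_0$ is affine. So the left side is complex linear, and both sides vanish. By \eqref{iso}, the real linear map $\lambda\mapsto\lambda'$ is a bijection from $\C^{n-1}$ onto the conjugate of $V_0$. The claim follows.

Write $w_{0,\sigma}$ for the value $w_0(0)$ attached to $\sigma$. By \eqref{dz}, $\Im w_{0,\sigma}=d_\sigma$. Take a symplectic basis consisting of dual bases of $L\xi$ and $L\eta$ and a symplectic basis of $V_0$. Then $\Omega=\tau\left(\begin{smallmatrix}S&0\\0&0\end{smallmatrix}\right)+\Omega^*(q,z)$, where $\Omega^*$ is holomorphic near the origin. By the claim,
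$$\Omega^*(0,0)=\begin{pmatrix}B&0\\0&\Omega_0\end{pmatrix},\qquad\Im\Omega_0>0.$$
If $x$ is the rational coordinate vector of $m\eta$, $m\in L$, then
$$x^tSx=\Tr(m\bar m),\qquad x^tBx=\sum_\sigma|\sigma(m)|^2w_{0,\sigma}.$$

For a rational vector $r$, put $\theta_r(\Omega)=\sum_{k}e^{\pi i(k+r)^t\Omega(k+r)}$, summed over integer vectors $k$. Choose a rational $r_0$ with $\theta_{r_0}(\Omega_0)\ne0$. (For $n=1$ the second block is absent.) For sufficiently small rational $x$, the ratio
$$\vartheta_m=\theta_{(x,r_0)}(\Omega)/\theta_{(0,r_0)}(\Omega)$$
is a power series in $z$ and a root of $q$. Its leading term on $z=0$ is
\begin{equation}\label{lead}
e^{\pi i\,x^tBx}\,q^{x^tSx/2}.
\end{equation}
Fix finitely many such $m$ for which the numbers $m\bar m$ span $L^+$ over $\Q$. For suitable $M\ge3$, these ratios of theta constants are rational functions defined over $\Qb$ on the moduli space $\mathcal A_{g,M}$ of principally polarized abelian varieties with level $M$ structure \cite{Ig}.

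\medskip
\emph{Step 3: each $\vartheta_m$ has algebraic coefficients.} Let $f_1,\dots,f_n$ be the given automorphic functions, and put $\partial_j=\partial/\partial f_j$. Let $W$ be the Jacobian of $(\log q,z')$ with respect to $(f_1,\dots,f_n)$, and set
$$\mathbf u=W^{-1/(n+1)}(\log q,z',1).$$
The matrix $\Phi$ with rows $\mathbf u,\partial_1\mathbf u,\dots,\partial_n\mathbf u$ has determinant $\pm1$. Each $\gamma\in\Gamma$ multiplies it on the right by a constant matrix. So the entries of $(\partial_j\Phi)\Phi^{-1}$ are automorphic functions. (For $n=1$ this is the Schwarzian derivative. For $n\ge2$, meromorphy at the cusps is automatic.) They have algebraic coefficients, because $\log q$ and the root of $W$ cancel from them.

Let $k_0$ be the field generated over $\Qb$ by these entries and the $f_j$. It is linearly disjoint from $\C$ over $\Qb$. Choose a smooth variety $U$ over $\Qb$ with function field $k_0$, on which the entries are regular and $(f_j)$ is \'etale. There is a dominant, generically finite rational map from $X$ to $U_\C$.

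The linear differential system for $\Phi$ is regular on $U$. So $\mathbf u$ continues to a local biholomorphism from the universal cover of $U(\C)$ to $\mathbb P^n$. Over a dense Zariski open subset of $U_\C$, the map from $X$ is a finite covering, and there this local biholomorphism takes values in $\B$. Being open, it takes values in $\B$ everywhere. Also, a subgroup of finite index in $\pi_1(U(\C))$ has holonomy $\Gamma$.

Finite \'etale covers of $U$ are defined over $\Qb$. After replacing $U$ by one of them, $\Omega$ induces a holomorphic map $\phi:U_\C\to\mathcal A_{g,M}$ whose monodromy group has finite index in $\Gamma$. This map is algebraic by Borel's theorem \cite{Bo}.

Spread $\phi$ out to a morphism $U\times T\to\mathcal A_{g,M}$ over $\Qb$, with $T$ smooth and irreducible and $\phi=\phi_{s_0}$ for some $s_0\in T(\C)$. For $s$ near $s_0$, the map $\phi_s$ gives a polarized variation on the same local system $\bigoplus V_\sigma$. The summands are irreducible and pairwise non-isomorphic, and each has two Hodge pieces. Deligne's theorem therefore gives $\phi_s=\phi$. Taking $s$ algebraic shows that $\phi$ is defined over $\Qb$.

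It follows that $\vartheta_m$ is algebraic over $k_0$. So its series has a finite orbit under $\Aut(\C/\Qb)$ acting on coefficients, and those coefficients are algebraic.

\medskip
\emph{Step 4: Baker's theorem.} Let $\mathcal L$ be the $\Q$-vector space of real logarithms of positive algebraic numbers. Taking absolute values in \eqref{lead} gives
$$\pi\sum_{\sigma:L^+\to\R}\sigma(\nu)\,d_\sigma\in\mathcal L$$
for $\nu=m\bar m$, and hence for all $\nu\in L^+$. Solve these equations for the $d_\sigma$, using dual bases for the trace form of $L^+$. We find $\Q$-linearly independent $\ell_1,\dots,\ell_r\in\mathcal L$ and elements $\kappa_1,\dots,\kappa_r\in L^+$ such that
$$\pi d_\sigma=\sum_j\sigma(\kappa_j)\,\ell_j\qquad\text{for all }\sigma.$$
For the identity embedding the left side is zero. By Baker's theorem \cite[Theorem 2.1]{Ba}, the $\ell_j$ are linearly independent over $\Qb$, so every $\kappa_j$ vanishes. Thus $d_\sigma=0$ for all $\sigma$. Theorem \ref{defect}(ii) gives $K=\Q$, and $\Gamma$ is arithmetic. \qed

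\medskip
\emph{Proof of Corollary \ref{veech}.} Weight zero is Theorem \ref{fourier}. Suppose $f\ne0$ has weight $k\ne0$ and algebraic coefficients. Put $g=f^{-1/k}$ locally, and let a dot denote $q\,d/dq$. Then $(g^3\ddot g)^k$ is an automorphic function with algebraic coefficients, so it is constant. This forces $g^2$ to be a polynomial in $\tau$. As $f$ is periodic, it is then constant. \qed

\appendix
\section{The Siegel domain: Basic formulas}

Let $Q_0$ be a non-degenerate Hermitian form of any signature on a space $V_0$. Give $\C\oplus V_0\oplus\C$ the Hermitian form $Q$, linear in the first variable, with values $\Im(\tau\bar u)+Q_0(v,v)$. Put $\xi=(1,0,0)$ and $N(\tau,v,u)=(u,0,0)$. Then $N=-2iQ(\,\cdot\,,\xi)\xi$.

The isometries acting trivially on the graded pieces of $\C\xi\subset\xi^\perp\subset\C\oplus V_0\oplus\C$ are
\begin{equation}\label{heis}
h(\lambda,t)(\tau,v,u)=\big(\tau-2iQ_0(v,\lambda)+(t-iQ_0(\lambda,\lambda))u,\ v+u\lambda,\ u\big),
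\end{equation}
with $\lambda\in V_0$ and $t\in\R$. They satisfy
\begin{equation}\label{square}
(h(\lambda,t)-1)^2=-2iQ_0(\lambda,\lambda)N.
\end{equation}
Section 2.2 is the case where $Q_0$ is negative definite.

Split $V_0=V_+\oplus V_-$ orthogonally, with inner products $Q_0$ on $V_+$ and $-Q_0$ on $V_-$. A maximal positive subspace $F$ meets $\C\xi\oplus V_-$ trivially. So it is a graph
\begin{equation}\label{graph}
F=\{(wu+b(v),\ v+ua+cv,\ u):u\in\C,\ v\in V_+\},
\end{equation}
where $w\in\C$, $a\in V_-$, $b\in V_+^*$ and $c\in\operatorname{Hom}(V_+,V_-)$. Positivity gives
\begin{equation}\label{bounds}
\|c\|<1,\qquad|a|^2<\Im w,\qquad|b|^2<4\Im w.
\end{equation}
The isometry $h(\lambda,t)$ fixes $c$, and acts on the other coordinates by
\begin{equation}\label{law}
\begin{aligned}
a&\mapsto a+\lambda_--c\lambda_+,\\
b&\mapsto b-2i\langle\,\cdot\,,\lambda_+\rangle+2i\langle c\,\cdot\,,\lambda_-\rangle,\\
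w&\mapsto w+2i\langle a,\lambda_-\rangle-b(\lambda_+)+t+i|\lambda_+|^2+i|\lambda_-|^2-2i\langle c\lambda_+,\lambda_-\rangle.
\end{aligned}
\end{equation}

Let $y(F)$ be the least value of $Q(f,f)$ over vectors $f\in F$ with $u=1$. Thus
\begin{equation}\label{min}
y(F)=\min_{v\in V_+}\Big(\Im\big(w+b(v)\big)+|v|^2-|a+cv|^2\Big).
\end{equation}
For $c=0$ this equals $\Im w-|a|^2-\frac14|b|^2$.

Let $C$ be the involution with eigenspaces $F$ and $F^\perp$, so that the Hodge norm is $\|v\|^2=Q(Cv,v)$. As $\xi$ is isotropic,
$$\|\xi\|^2=2\max_{0\neq f\in F}\frac{|Q(f,\xi)|^2}{Q(f,f)}=\frac1{2y(F)}.$$
Consequently
\begin{equation}\label{norm}
\|N\|=1/y(F),\qquad\tr(NC)=-i/y(F).
\end{equation}

Finally let $N'=-2iQ(\,\cdot\,,\xi')\xi'$ be a second such operator, with height function $y'$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
|\tr(NN')|=4|Q(\xi,\xi')|^2\le\frac1{y(F)\,y'(F)}.
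\end{equation}
In signature $(1,n)$, equality holds for $F=\C(\xi+s\xi')$ whenever $sQ(\xi',\xi)>0$. These lines form the real geodesic from $\xi$ to $\xi'$.

\begin{thebibliography}{99}\small
\bibitem{BFMS} U. Bader, D. Fisher, N. Miller, M. Stover: \emph{Arithmeticity, superrigidity and totally geodesic submanifolds of $\SU(1,n)$.} Invent. Math. 233 (2023).
\bibitem{Ba} A. Baker: \emph{Transcendental Number Theory.} Cambridge University Press, 1975.
\bibitem{BU} G. Baldi, E. Ullmo: \emph{Special subvarieties of non-arithmetic ball quotients and Hodge theory.} Ann. of Math. 197 (2023).
\bibitem{Bo} A. Borel: \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem.} J. Differential Geom. 6 (1972).
\bibitem{CW} P. Cohen, J. Wolfart: \emph{Modular embeddings for some non-arithmetic Fuchsian groups.} Acta Arith. 56 (1990).
\bibitem{De} P. Deligne: \emph{Un th\'eor\`eme de finitude pour la monodromie.} In Discrete Groups in Geometry and Analysis, Birkh\"auser, 1987.
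\bibitem{DM} P. Deligne, G. D. Mostow: \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy.} Publ. Math. IH\'ES 63 (1986).
\bibitem{Der} M. Deraux: \emph{A new nonarithmetic lattice in $\PU(3,1)$.} Algebr. Geom. Topol. 20 (2020).
\bibitem{DPP} M. Deraux, J. R. Parker, J. Paupert: \emph{New non-arithmetic complex hyperbolic lattices.} Invent. Math. 203 (2016).
\bibitem{DGMS} C. F. Doran, T. Gannon, H. Movasati, K. M. Shokri: \emph{Automorphic forms for triangle groups.} Commun. Number Theory Phys. 7 (2013).
\bibitem{EG} H. Esnault, M. Groechenig: \emph{Cohomologically rigid local systems and integrality.} Selecta Math. 24 (2018).
\bibitem{GR} H. Garland, M. S. Raghunathan: \emph{Fundamental domains for lattices in ($\R$-)rank 1 semisimple Lie groups.} Ann. of Math. 92 (1970).
\bibitem{GPS} M. Gromov, I. Piatetski-Shapiro: \emph{Non-arithmetic groups in Lobachevsky spaces.} Publ. Math. IH\'ES 66 (1988).
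\bibitem{Ig} J. Igusa: \emph{Theta Functions.} Springer, 1972.
\bibitem{KS} R. Kenyon, J. Smillie: \emph{Billiards on rational-angled triangles.} Comment. Math. Helv. 75 (2000).
\bibitem{Mc} C. McMullen: \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces.} J. Amer. Math. Soc. 16 (2003).
\bibitem{Mo} T. Mochizuki: \emph{Kobayashi--Hitchin correspondence for tame harmonic bundles and an application.} Ast\'erisque 309 (2006).
\bibitem{Mok} N. Mok: \emph{Projective algebraicity of minimal compactifications of complex-hyperbolic space forms of finite volume.} Progr. Math. 296 (2012).
\bibitem{Moe} M. M\"oller: \emph{Variations of Hodge structures of a Teichm\"uller curve.} J. Amer. Math. Soc. 19 (2006).
\bibitem{MZ} M. M\"oller, D. Zagier: \emph{Modular embeddings of Teichm\"uller curves, derivatives of modular forms, and generalized theta functions.} Compos. Math. 152 (2016).
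\bibitem{MS} H. Movasati, K. M. Shokri: \emph{Automorphic forms for triangle groups: integrality properties.} J. Number Theory 145 (2014).
\bibitem{Pa} J. Paupert: \emph{Non-discrete hybrids in $\SU(2,1)$.} Geom. Dedicata 157 (2012).
\bibitem{Sch} W. Schmid: \emph{Variation of Hodge structure: the singularities of the period mapping.} Invent. Math. 22 (1973).
\bibitem{SW} P. Schmutz Schaller, J. Wolfart: \emph{Semi-arithmetic Fuchsian groups and modular embeddings.} J. London Math. Soc. 61 (2000).
\bibitem{Sh} G. Shimura: \emph{The arithmetic of automorphic forms with respect to a unitary group.} Ann. of Math. 107 (1978).
\bibitem{Ta} K. Takeuchi: \emph{Arithmetic triangle groups.} J. Math. Soc. Japan 29 (1977).
\bibitem{Vi} E. B. Vinberg: \emph{Rings of definition of dense subgroups of semisimple linear groups.} Math. USSR Izv. 5 (1971).
\bibitem{We} J. Wells: \emph{Non-arithmetic hybrid lattices in $\PU(2,1)$.} Geom. Dedicata 208 (2020).
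\bibitem{Wo} J. Wolfart: \emph{Eine arithmetische Eigenschaft automorpher Formen zu gewissen nicht-arithmetischen Gruppen.} Math. Ann. 262 (1983).
\bibitem{Xi} L. Xiang: \emph{Joint algebraic independence of Gamma values, prime logarithms, odd zeta and even beta values.} arXiv:2612.21001.
\end{thebibliography}

\end{document}
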